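\documentclass{amsbook}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\frontmatter
\title{Framings, Dilation Norms, and a Banach Space without a Basis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B15; Secondary 46B03, 46B28, 46G10, 47A53}
\keywords{framings, operator-valued measures, dilation norms, unconditional
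bases, complemented subspaces, Fredholm index}

\begin{abstract}
A Banach space has a framing exactly when it is isomorphic to a complemented
subspace of a space with an unconditional basis. We show that such a space need
not have a Schauder basis of any kind. The example is uniformly convex, the
scalars may be real or complex, and the projection may have norm arbitrarily
close to one. We start from the operator-valued measure of the Bergman kernel on
a compact quotient of the complex two-ball. We give its dilation space a random
dilation norm, for which the measure stays bounded while every bounded operator
is nearly local. A nearly local idempotent has an integer index at most points,
and a spectral gap prevents this index from changing along the partial sums of a
basis.
\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\chapter*{Introduction}

We study the relation between framings and bases. A framing of a Banach space is
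an unconditionally convergent reconstruction formula in which the vectors may be
redundant. Casazza, Han and Larson \cite{CHL} showed that every framing dilates
to an unconditional basis of a larger space. Han, Larson, Liu and Liu
\cite{HLLL} extended this to all operator-valued measures. Their central idea is
that the dilation exists algebraically, so that the real work is to choose a
\emph{dilation norm} on it, and that there are many such norms. The norms built
below are dilation norms in this sense. We address a question which they do not consider:
\begin{quote}
\emph{Does every complemented subspace of a space with an unconditional basis
have a Schauder basis?}
\end{quote}

This question lies between two classical ones. If the word ``unconditional'' is
deleted, it asks whether the bounded approximation property implies the
existence of a basis \cite{JRZ,Pe}, and Szarek \cite{Sz} showed that it does
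not. If the word is repeated in the conclusion, it becomes Problem 1.d.4 of
Lindenstrauss and Tzafriri \cite{LT}. The answer is positive for complemented
subspaces of $L_p[0,1]$, $1<p<\infty$ \cite{JRZ}, and for spaces which in
addition have an unconditional decomposition into subspaces of bounded dimension
\cite{CK}. To our knowledge the general case has remained open. Our main result
settles it.

\bigskip
\noindent{\bf Theorem A.} {\it Let $\varepsilon>0$. Over either the real or the
complex field, there are a uniformly convex Banach space $Z$ with a
$1$-unconditional basis and a projection on $Z$, of norm at most
$1+\varepsilon$, whose range has no Schauder basis.}

\bigskip
\noindent{\bf Corollary B.} {\it There is a uniformly convex Banach space which
has a framing and has no Schauder basis.}
\bigskip

In the complex case $\varepsilon$ cannot be $0$, by a theorem of Kalton and Wood
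\cite{KW}. Theorem A contains Szarek's theorem, and it implies a negative answer
to Problem 1.d.4. We claim no priority for the latter consequence. We recall a
2026 announcement by A.~Acuaviva of a counterexample to that problem, in which
the complemented subspace does have a Schauder basis. We have not been able to
check this reference, and nothing below depends on it.

Szarek's construction uses random spaces of Gluskin type \cite{Gl} which carry
very few operators. A space with a framing carries a large supply of operators,
namely the values of the induced measure, so a different obstruction is needed.
Ours is topological. The finite-dimensional form of the result is the following.
Here $\gamma_2$ is the norm of factorization through Hilbert space.

\bigskip
\noindent{\bf Theorem C.} {\it For all $\varepsilon>0$ and $C\ge1$ there is a
finite-dimensional space $Y$ whose identity factors, with constant
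$1+\varepsilon$, through a space with a $1$-unconditional basis, and on which
there are no operators $0=Q_0,Q_1,\dots,Q_N=I$ with
\[
\|Q_i\|\le C,\qquad \gamma_2(Q_i-Q_i^2)\le C,\qquad \gamma_2(Q_{i+1}-Q_i)\le C .
\]}

The space $Y$ consists of automorphic forms on a compact quotient $\Sigma$ of the
unit ball of $\C^2$. For a suitable dilation norm, the kernel of every bounded
operator on $Y$ is concentrated near the diagonal of $\Sigma\times\Sigma$
(Theorem \ref{th:local}). Near most points of $\Sigma$, each $Q_i$ therefore
resembles an idempotent on the ball, and such an idempotent has an index. The
index is $0$ for the zero operator and $2$ for the identity. Along the chain
there must then be an operator which has index $0$ on a substantial part of
$\Sigma$ and nonzero index on another. The two parts are separated by a thin set,
and the spectral gap of $\Sigma$ forbids this.

Several ingredients are borrowed. The index of a localized projection is the
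Hall index of mathematical physics \cite{ASS,Ki}, and it is known to obstruct
localized Wannier bases \cite{Th,BPCMM,LuT}. The Toeplitz index computed in
Chapter 4 goes back to Venugopalkrishna \cite{Ve}. Gowers and Maurey \cite{GM}
combined restricted operator algebras with $K$-theory to solve other Banach space
problems. The passage from Theorem C to Theorem A, by means of exponents tending
to $2$, follows Szarek \cite{Sz}. The only deep result we quote is Clozel's
spectral gap theorem \cite{Cl}.

Chapter 1 collects the background. Chapter 2 introduces the measure and its
dilation norms, and Chapter 3 proves the locality theorem. Chapter 4 defines the
index and proves Theorem C. The example is assembled in Chapter 5.

\chapter{Preliminaries}

\section{Framings and Operator-valued Measures}

A \emph{framing} of a Banach space $X$ is a sequence $(x_i,y_i)$ in
$X\times X^*$ such that $x=\sum_i y_i(x)x_i$ unconditionally for every $x\in X$.
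It induces the operator-valued measure $E(B)=\sum_{i\in B}x_i\otimes y_i$. A
\emph{dilation} of an operator-valued measure $E$ is a factorization
$E(B)=RF(B)J$, where $F$ is a projection-valued measure on another Banach space
and $R,J$ are bounded. The norm which that space induces on the span of the
vectors $F(B)Jx$ is a \emph{dilation norm} of $E$ \cite[Theorems A and B]{HLLL}.
In particular, suppose $RJ=I_X$ and the identity factors in this way through a
space with an unconditional basis $(e_i)$. Then $(Re_i,J^*e_i^*)$ is a framing
of $X$, so Corollary B follows from Theorem A.

The scalars are complex until the end of Chapter 5. For an operator $T$ we write
$\gamma_2(T)$ for the infimum of $\|T_1\|\|T_2\|$ over all factorizations
$T=T_2T_1$ through a Hilbert space.

\begin{definition}
A \emph{$C$-chain} on a finite-dimensional space is a sequence of operators
$0=Q_0,\dots,Q_N=I$ satisfying the three inequalities of Theorem C.
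\end{definition}

\section{The Ball}

Let $\B$ be the unit ball of $\C^2$ and let $G$ be its group of holomorphic
automorphisms. This group is connected and transitive. Let $d$ be the invariant
Riemannian distance with $d(0,z)=\operatorname{artanh}|z|$, and let $D(z,R)$
denote closed balls. The invariant measure is $d\mu=(1-|z|^2)^{-3}dv$, where $v$
is normalized volume, and $\mu(D(z,R))=\sinh^4R$.

Fix an integer $m\ge10$. For $g\in G$ put
\[
\chi_g=\det g'/|\det g'|,\qquad j_g=\diag(\chi_g^m,\overline{\chi_g}^{\,m}).
\]
Let $\cO$ be the space of functions $f:\B\to\C^2$ of the form
\[
f(z)=(1-|z|^2)^{3m/2}\bigl(h_1(z),\overline{h_2(z)}\bigr),
\qquad h_1,h_2\text{ holomorphic}.
\]
The group acts on $\cO$ by $f\mapsto j_g\cdot(f\circ g)$, and on $2\times2$
matrix kernels by
\[
K^g(z,w)=j_g(z)K(gz,gw)j_g(w)^*,\qquad K^{gh}=(K^g)^h .
\]
We write $|\cdot|$ for the operator norm of a matrix. Set
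\[
\pi(z,w)=c_m\frac{\bigl((1-|z|^2)(1-|w|^2)\bigr)^{3m/2}}{(1-\langle z,w\rangle)^{3m}},
\qquad \Pi=\diag(\pi,\overline\pi),
\]
where $c_m=(3m-1)(3m-2)/2$. The following facts about weighted Bergman kernels
are standard \cite[Chapters 2 and 7]{Ru}. We have $\Pi^g=\Pi$ and
$|\Pi(z,w)|=c_m\cosh^{-3m}d(z,w)$. The kernel $\Pi$ gives the orthogonal
projection of $L_2(\mu;\C^2)$ onto $\cO\cap L_2$, and it reproduces every bounded
member of $\cO$.

We write $\alpha\lesssim\beta$ if $\alpha\le c\beta$ with $c$ depending only on $m$.

\section{Compact Quotients}

\begin{theorem}[\cite{Cl}]\label{th:gap}
There are $\lambda>0$ and a sequence of torsion-free cocompact lattices
$\Gamma\subset G$ with the following properties. The injectivity radii of the
manifolds $\Sigma=\Gamma\backslash\B$ tend to infinity, and the first positive
eigenvalue of the Laplacian of each $\Sigma$ is at least $\lambda$.
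\end{theorem}

For instance, take the special unitary group of the form
$|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2$ over $\mathbb Q(\sqrt2,i)$, and its principal
congruence subgroups of levels $3^l$. These are cocompact, normal in a fixed
lattice, and decrease to the trivial group. This gives the statement about
injectivity radii. The uniform eigenvalue bound for congruence quotients is
Clozel's theorem.

From now on $\Sigma$ is one of these manifolds, of injectivity radius at least
$1$. We keep the notation $d$, $D$, $\mu$ on $\Sigma$, and we identify $\Sigma$
with a relatively compact Borel fundamental domain in $\B$ when evaluating
functions.

\begin{lemma}\label{le:gap}
If $\Omega,\Omega'\subset\Sigma$ are Borel sets at distance at least $1$, then
\[
\lambda\,\mu(\Omega)\mu(\Omega')\le
\mu(\Sigma)\,\mu\bigl(\Sigma\setminus(\Omega\cup\Omega')\bigr).
\]
\end{lemma}
\begin{proof}
Assume $\Omega\ne\emptyset$ and let $h=\min(1,d(\cdot,\Omega))$. Then
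$|\nabla h|\le1$, and $\nabla h=0$ almost everywhere on $\Omega\cup\Omega'$. If
$\bar h$ is the mean of $h$, then
\[
\mu(\Sigma)\int|h-\bar h|^2=\tfrac12\iint|h(z)-h(w)|^2\ge\mu(\Omega)\mu(\Omega').
\]
Now use $\lambda\int|h-\bar h|^2\le\int|\nabla h|^2$.
\end{proof}

Fix a maximal $1$-separated set $S\subset\Sigma$, put $n=|S|$, and partition
$\Sigma$ into Borel sets $V_x\subset D(x,1)$, $x\in S$. By volume comparison,
$n\lesssim\mu(\Sigma)\lesssim n$ and
\begin{equation}\label{eq:growth}
\mu(D(z,R))\lesssim e^{4R},\qquad |S\cap D(z,R)|\lesssim e^{4R}.
\end{equation}
In the same way, a ball of radius $R$ in $\B$ contains $\lesssim e^{4R}$ points
of any $\Gamma$-orbit.

\chapter{Dilation Norms}

\section{The Bergman Measure}

Let $Y$ be the space of $\Gamma$-invariant members of $\cO$. It is
finite-dimensional by Montel's theorem. For $f\in Y$ the modulus $|f|$ is a
function on $\Sigma$. Put
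\[
P(z,w)=\sum_{\gamma\in\Gamma}j_\gamma(z)\Pi(\gamma z,w).
\]
Unfolding the reproducing formula shows that $P$ is the kernel of the orthogonal
projection of $L_2(\Sigma;\C^2)$ onto $Y$. Since $|\Pi|\lesssim e^{-30d}$,
counting orbit points gives
\begin{equation}\label{eq:P}
|P(z,w)|\lesssim e^{-25d(z,w)}\qquad(z,w\in\Sigma).
\end{equation}
The same count shows that, for each fixed $R$,
\begin{equation}\label{eq:PPi}
\sup_{g\in G}\ \sup_{z,w\in D(0,R)}|P^g(z,w)-\Pi(z,w)|\longrightarrow0
\end{equation}
as the injectivity radius tends to infinity.

The formula $E(B)f=P(1_Bf)$ defines an operator-valued probability measure on $Y$.
Multiplication by $1_B$ on $L_2(\Sigma;\C^2)$ is its Hilbertian dilation. We keep
this dilation and change its norm.

\section{Colored Dilation Norms}

\begin{definition}\label{de:norm}
Let $\frac32\le r<p<2$, and let $c_1,c_2:S\to\{1,\dots,M\}$ be two maps, called
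\emph{colorings}. The \emph{blocks} are the nonempty sets $c_i^{-1}(c)$, indexed by
the pairs $(i,c)$. For a block $A$ put
\[
\omega_A(z)=\sum_{x\in A}e^{-16d(x,z)}.
\]
Let $L$ be the space of measurable $f:\Sigma\to\C^2$ with finite norm
\[
\|f\|=\Bigl(\sum_A\Bigl(\int_\Sigma|f|^r\omega_A\,d\mu\Bigr)^{p/r}\Bigr)^{1/p}.
\]
From now on $Y$ carries this norm.
\end{definition}

Each point of $S$ lies in exactly two blocks. Hence
\begin{equation}\label{eq:omega}
1\lesssim\sum_A\omega_A(z)\lesssim1,\qquad \omega_A(z)\le e^{16d(z,w)}\omega_A(w).
\end{equation}
Define
\[
a_m=\int_\B|\Pi(0,w)|\,d\mu(w),\qquad
b_m=\int_\B|\Pi(0,w)|\bigl(e^{16d(0,w)}-1\bigr)\,d\mu(w).
\]
In polar coordinates,
\[
b_m=4c_m\int_0^\infty(e^{16t}-1)\sinh^3t\,\cosh^{1-3m}t\,dt=O(m^{-1/2}).
\]

\begin{proposition}\label{pr:dil}
For all colorings the following hold.
\begin{enumerate}
\item[(i)] $\|P\|_{L\to L}\le a_m^{2/r-1}+b_m$. Thus Definition \ref{de:norm}
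gives a dilation norm of $E$.
\item[(ii)] $\|f+g\|^2+\|f-g\|^2\le2^{2/r}(\|f\|^2+\|g\|^2)$ for $f,g\in L$.
\item[(iii)] For every $\theta>0$ there are a finite-dimensional subspace
$Z\subset L$ with a $1$-unconditional basis and operators $J:Y\to Z$, $R:Z\to Y$
such that $RJ=I$, $\|J\|\le1+\theta$ and $\|R\|\le(1+\theta)\|P\|$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By unfolding, $P$ has norm at most $a_m$ on $L_1$. It has norm at most $1$ on
$L_2$, hence at most $a_m^{2/r-1}$ on $L_r$. By \eqref{eq:omega}, the kernel of
$\omega_A^{1/r}P\omega_A^{-1/r}-P$ is bounded by $|P(z,w)|(e^{16d(z,w)}-1)$.
Distances in $\Sigma$ do not exceed distances in $\B$, so unfolding and the Schur
test bound this operator by $b_m$. This gives the required bound on each space
$L_r(\omega_A\,d\mu)$, and therefore on $L$.

(ii) Minkowski's inequality shows that the norm is $2$-concave and $r$-convex with
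constants one. Thus
\begin{align*}
(\|f+g\|^2+\|f-g\|^2)^{1/2}&\le\sqrt2\,\bigl\|(|f|^2+|g|^2)^{1/2}\bigr\|\\
&\le\sqrt2\,(\|f\|^r+\|g\|^r)^{1/r}\le2^{1/r}(\|f\|^2+\|g\|^2)^{1/2}.
\end{align*}

(iii) Partition the fundamental domain into finitely many Borel sets $\Omega_i$ of
small diameter in $\B$, and choose $w_i\in\Omega_i$. Let $Z$ be spanned by the
functions $1_{\Omega_i}e_l$, $l=1,2$, and put $Jf=\sum_if(w_i)1_{\Omega_i}$. As the
mesh tends to zero, $J$ tends in norm to the inclusion of $Y$ in $L$, because $Y$
is a finite-dimensional space of uniformly continuous functions. Hence $PJ\to I_Y$,
and we may take $R=(PJ)^{-1}P|_Z$.
\end{proof}

\section{Estimates for Kernels}

For $f\in Y$ and $x\in S$ write $f^\sharp(x)=\sup_{V_x}|f|$.

\begin{lemma}\label{le:basic}
{\rm(i)} For $f\in Y$ and every block $A$,
\[
\sum_{x\in A}f^\sharp(x)^r\lesssim\|f\|^r,\qquad
\sum_{x\in S}f^\sharp(x)^p\lesssim\|f\|^p .
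\]
{\rm(ii)} If $B\subset S$, and $w_y\in V_y$, $|\xi_y|\le1$ for $y\in B$, then
\[
\Bigl\|\sum_{y\in B}P(\cdot,w_y)\xi_y\Bigr\|^r
\lesssim\Bigl\|\Bigl(\sum_{y\in B}\omega_A(y)\Bigr)_A\Bigr\|_{\ell_{p/r}}\lesssim|B| .
\]
\end{lemma}
\begin{proof}
(i) The reproducing formula, \eqref{eq:P} and Jensen's inequality give
\[
f^\sharp(x)^r\lesssim\int e^{-25d(x,w)}|f(w)|^r\,d\mu(w).
\]
Hence $\sum_{x\in A}f^\sharp(x)^r\lesssim\int|f|^r\omega_A$. Both assertions
follow, the second because $r<p$.

(ii) The modulus of the function is $\lesssim h$, where
$h(z)=\sum_{y\in B}e^{-25d(z,y)}\lesssim1$. By \eqref{eq:omega} and
\eqref{eq:growth},
\[
\int h^r\omega_A\lesssim\int h\,\omega_A\lesssim\sum_{y\in B}\omega_A(y).
\]
For the last inequality, bound the $\ell_{p/r}$ norm by the $\ell_1$ norm.
\end{proof}

An operator $T$ on $Y$ has a kernel, defined by
$T(z,w)\xi=\bigl(T[P(\cdot,w)\xi]\bigr)(z)$. Kernels compose by integration over
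$\Sigma$, the kernel of the identity is $P$, and $T^\gamma=T$ for
$\gamma\in\Gamma$. The norm $|T(z,w)|$ is a function on $\Sigma\times\Sigma$. Put
\[
t_T(x,y)=\sup\{|T(z,w)|:z\in V_x,\ w\in V_y\}.
\]

\begin{lemma}\label{le:op}
Let $1/p+1/p'=1$. For every operator $T$ on $Y$:
\begin{enumerate}
\item[(i)] $\sum_xt_T(x,y)^p\lesssim\|T\|^p$ for all $y\in S$;
\item[(ii)] $\sum_{y\in B}t_T(x,y)\lesssim\|T\|\,|B|^{1/r}$ for all $x\in S$ and
$B\subset S$;
\item[(iii)] $\sum_x\max_yt_T(x,y)^2\lesssim\gamma_2(T)^2n^{2/p'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Since $T(z,w)=\int T(z,v)P(v,w)\,d\mu(v)$, we have
\[
t_T(x,y)\lesssim\int e^{-25d(v,y)}\sum_{l=1}^2\bigl(T(\cdot,v)e_l\bigr)^\sharp(x)\,d\mu(v).
\]
By Lemma \ref{le:basic}(ii), $\|T(\cdot,v)e_l\|\lesssim\|T\|$. Apply Minkowski's
inequality and Lemma \ref{le:basic}(i).

(ii) Fix $v\in\Sigma$, points $w_y\in V_y$, and $l\in\{1,2\}$. Choose unit vectors
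$\xi_y$ such that $\langle T(v,w_y)\xi_y,e_l\rangle$ is the length of the $l$-th
row of $T(v,w_y)$. The sum of these numbers is $\langle(Tf)(v),e_l\rangle$, where
$f=\sum_yP(\cdot,w_y)\xi_y$. Lemma \ref{le:basic} therefore gives
\[
\sum_{y\in B}\sup_{w\in V_y}|T(v,w)|\lesssim\|T\|\,|B|^{1/r}.
\]
Now use $T(z,w)=\int P(z,v)T(v,w)\,d\mu(v)$ and \eqref{eq:P}.

(iii) Let $T=T_2T_1$ be a factorization through a Hilbert space, with
$\|T_1\|\le1$. For $z_x\in V_x$ and unit vectors $\eta_x$ put
$\varphi_x(f)=\langle f(z_x),\eta_x\rangle$. Lemma \ref{le:basic}(i) and H\"older's
inequality give $\|\sum_x\pm\varphi_x\|\lesssim n^{1/p'}$ for all signs. Averaging
over the signs in Hilbert space, we obtain
\[
\sum_x\|\varphi_xT_2\|^2\lesssim\|T_2\|^2n^{2/p'} .
\]
Also $|\langle T(z_x,w)\xi,\eta_x\rangle|\lesssim\|\varphi_xT_2\|$ for all $w$ and
all $|\xi|\le1$. Take the supremum over the $z_x$ and $\eta_x$.
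\end{proof}

\chapter{Locality of Operators}

We now choose the colorings. The norm of Definition \ref{de:norm} is of
$\ell_r$ type along a block, and of $\ell_p$ type along a set which is scattered
among different blocks. A bounded operator cannot carry a scattered set into a
block. For random colorings, every map which moves many points far away does
exactly this.

\section{Random Colorings}

\begin{lemma}\label{le:random}
Let $0<\delta<1$ and let $k,\nu$ be positive integers. If $n$ is large enough,
there are $M$ and colorings $c_1,c_2$ with the following property. Suppose that
$\rho\in\{1,\dots,\nu\}$, that $U\subset S$ has $|U|\ge\delta n$, and that
$\sigma:U\to S$ is injective with $d(y,\sigma(y'))>\rho$ for all $y,y'\in U$.
Then there is $B\subset U$ with $|B|=k$ such that
\begin{enumerate}
\item[(i)] $\sigma(B)$ is contained in a block;
\item[(ii)] no block meets more than one of the balls $D(y,\rho)$, $y\in B$.
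\end{enumerate}
\end{lemma}
\begin{proof}
Let $M=\lfloor\delta n/(10k)\rfloor$, and choose all values $c_i(x)$ independently
and uniformly. The expected size of a block is bounded independently of $n$. So
with probability tending to one, every block has at most $n^{1/10}$ points. Call
this event $\mathcal E$.

Fix $\rho$, $U$ and $\sigma$. Join two distinct points $y,y'\in U$ by an edge if
some block meets both $D(y,\rho)$ and $D(y',\rho)$. This graph depends only on the
colors of points within distance $\rho$ of $U$, and none of these points lies in
$\sigma(U)$. Condition on these colors. Then $c_1\circ\sigma$ and $c_2\circ\sigma$
are independent, uniformly distributed maps from $U$ to $\{1,\dots,M\}$. On
$\mathcal E$, the closed neighborhood of each vertex has
$\lesssim e^{8\nu}n^{1/10}$ points by \eqref{eq:growth}. So for large $n$ it
suffices to consider graphs whose closed neighborhoods have at most $n^{1/5}$
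points.

Call a map $h:U\to\{1,\dots,M\}$ \emph{bad} if it is constant on no independent
set of size $k$. If the set $B$ does not exist, then $c_1\circ\sigma$ and
$c_2\circ\sigma$ are both bad. Given a bad map, choose a maximal independent
subset of each of its level sets, and call the chosen points \emph{centers}. There
are at most $kM\le|U|/10$ centers, and every point of $U$ has a center of the same
color in its closed neighborhood. So $h$ is determined by the set of centers, their
colors, and one choice from each closed neighborhood. The number of bad maps is
therefore at most $2^nn^{|U|/10}n^{|U|/5}$.

For large $n$ we have $M\ge\delta n/(20k)$. A uniformly distributed map is thus
bad with probability at most $K^nn^{-0.7|U|}$, where $K=40k/\delta$. Both maps are
bad with probability at most $K^{2n}n^{-1.4|U|}$. For a given value of $|U|$ there
are at most $2^nn^{|U|}$ pairs $(U,\sigma)$. Hence the probability that
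$\mathcal E$ holds and the conclusion fails is at most
\[
\nu\,n\,(2K^2)^nn^{-0.4\delta n},
\]
which tends to zero.
\end{proof}

\section{The Locality Theorem}

\begin{theorem}\label{th:local}
Fix $\frac32\le r<p<2$ and a positive integer $\nu$. If $n$ is large enough, the
colorings can be chosen with the following property. For every operator $T$ on $Y$
there is a set $W_T\subset S\times S$ with $|W_T|\le n/\nu$ such that
\[
t_T(x,y)\lesssim\|T\|\,e^{-6\min(d(x,y),\nu)}\qquad\text{for all }(x,y)\notin W_T .
\]
\end{theorem}
\begin{proof}
We may assume $\|T\|=1$. Choose $k$ with $k^{1/p-1/r}\le e^{-6\nu}$.

\emph{Step 1.} Suppose that $\rho\in\{1,\dots,\nu\}$, that $|B|=k$, and that
$\sigma:B\to S$ is an injection for which (i) and (ii) of Lemma \ref{le:random}
hold. We claim that
\begin{equation}\label{eq:test}
\frac1k\sum_{y\in B}t_T(\sigma(y),y)\le C_1e^{-6\rho},
\end{equation}
where $C_1\ge1$ depends only on $m$.

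Choose $z_y\in V_{\sigma(y)}$, $w_y\in V_y$ and unit vectors $\xi_y,\eta_y$ with
\[
\langle T(z_y,w_y)\xi_y,\eta_y\rangle\ge\tfrac12t_T(\sigma(y),y).
\]
For signs $\epsilon=(\epsilon_y)$ put
\[
f_\epsilon=\sum_{y\in B}\epsilon_yP(\cdot,w_y)\xi_y,\qquad
\varphi_\epsilon(f)=\sum_{y\in B}\epsilon_y\langle f(z_y),\eta_y\rangle .
\]
The average of $\varphi_\epsilon(Tf_\epsilon)$ over the signs is at least
$\frac12\sum_yt_T(\sigma(y),y)$. Since $\sigma(B)$ lies in one block, Lemma
\ref{le:basic}(i) gives $\|\varphi_\epsilon\|\lesssim k^{1-1/r}$.

To estimate $f_\epsilon$, write $\omega_A(y)=\omega_A'(y)+\omega_A''(y)$, where
$\omega_A'(y)$ collects the terms with $d(x,y)\le\rho$. For each $A$, at most one
$y\in B$ has $\omega_A'(y)\neq0$. So the family $(\sum_y\omega_A'(y))_A$ has
supremum $\lesssim1$ and sum $\lesssim k$, and its $\ell_{p/r}$ norm is
$\lesssim k^{r/p}$. By \eqref{eq:growth}, the family $(\sum_y\omega_A''(y))_A$ has
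sum $\lesssim ke^{-12\rho}$. Lemma \ref{le:basic}(ii) now gives
\[
\|f_\epsilon\|\lesssim k^{1/p}+k^{1/r}e^{-12\rho/r}\lesssim k^{1/r}e^{-6\rho}.
\]
Multiplying the two bounds proves \eqref{eq:test}.

\emph{Step 2.} For $\rho=1,\dots,\nu$ let
\[
W_\rho=\{(x,y):d(x,y)>\rho,\ t_T(x,y)>C_1e^{-6\rho}\}.
\]
By Lemma \ref{le:op}(i) and (ii), each row and each column of $W_\rho$ has at most
$\Delta$ elements, where $\Delta$ depends only on $m$ and $\nu$. Say that two
distinct pairs $(x,y),(x',y')\in W_\rho$ \emph{conflict} if $x=x'$, or $y=y'$, or
$d(x,y')\le\rho$, or $d(x',y)\le\rho$. By \eqref{eq:growth}, each pair conflicts
with fewer than $\Delta'$ others, where $\Delta'\ge2$ depends only on $m$ and $\nu$.

Choose the colorings by Lemma \ref{le:random} with $\delta=1/(\nu^2\Delta')$. This
choice does not depend on $T$. If $|W_\rho|>n/\nu^2$, a greedy selection gives at
least $\delta n$ pairs without conflicts. These pairs have the form
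$(\sigma(y),y)$, $y\in U$, with $U$ and $\sigma$ as in that lemma. The set $B$
which the lemma provides contradicts \eqref{eq:test}. Hence $|W_\rho|\le n/\nu^2$.

Put $W_T=\bigcup_\rho W_\rho$, and let $(x,y)\notin W_T$. If $d(x,y)\le1$, the
required estimate follows from Lemma \ref{le:op}(i). Otherwise use the definition
of $W_\rho$ with $\rho=\min(\lceil d(x,y)\rceil-1,\nu)$.
\end{proof}

\chapter{The Index of an Idempotent}

\section{Idempotents on the Ball}

Let $\cK$ be the space of continuous $2\times2$ matrix kernels $K$ on
$\B\times\B$ such that the columns of $K(\cdot,w)$ and of $K(z,\cdot)^*$ belong to
$\cO$ for all $z,w$. It is invariant under $G$, and it contains the kernels of all
operators on $Y$. The metric
\[
\varrho(K,K')=\sum_{R=1}^\infty2^{-R}
\min\Bigl(1,\sup_{z,w\in D(0,R)}|K(z,w)-K'(z,w)|\Bigr)
\]
describes locally uniform convergence. By Montel's theorem, uniformly bounded
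subsets of $\cK$ are relatively compact. We have
\begin{equation}\label{eq:shift}
\varrho(K^h,K'^h)\le2\varrho(K,K')\qquad\text{if }d(h0,0)\le1,
\end{equation}
and $K\mapsto K^h$ is an isometry if $h0=0$.

\begin{definition}
Let $b$ be a constant with $|\Pi|\le be^{-6d}$. We denote by $\cQ=\cQ(b)$ the set
of all $K\in\cK$ such that
\[
|K(z,w)|\le be^{-6d(z,w)},\qquad \int_\B K(z,v)K(v,w)\,d\mu(v)=K(z,w).
\]
\end{definition}

The set $\cQ$ is $G$-invariant and contains $0$ and $\Pi$. It is compact, by
Montel's theorem and dominated convergence.

\begin{proposition}\label{pr:index}
There is a continuous $G$-invariant function $\iota:\cQ\to\Z$ with $\iota(0)=0$ and
$\iota(\Pi)=2$.
\end{proposition}
\begin{proof}
Let $\cH=L_2(\B,\mu;\C^2)\otimes\C^2$. By the Schur test, the kernels $K\in\cQ$
act on the first factor as uniformly bounded idempotents. If $K_i\to K$ in $\cQ$,
then $K_i\to K$ and $K_i^*\to K^*$ strongly; this is seen by testing on compactly
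supported functions. Let $u$ be multiplication by the matrix
\[
u(z)=\begin{pmatrix}z_1&-\bar z_2\\ z_2&\bar z_1\end{pmatrix}
\]
acting on the second factor. Then $u^*u=uu^*=|z|^2$. Put
\[
F_K=KuK+(I-K),\qquad F'_K=Ku^*K+(I-K).
\]

\emph{Step 1: $F_K$ is Fredholm.} The kernels of $[u,K]$, $[u^*,K]$ and
$(1-|z|^2)K$ are bounded by
\[
b\,(|z-w|+1-|z|^2)\,e^{-6d(z,w)}.
\]
For each fixed $R'$, the middle factor tends to zero as $|z|\to1$, uniformly over
$d(z,w)\le R'$. So by the Schur test, the parts of these kernels outside
$D(0,R)\times D(0,R)$ have norms tending to zero as $R\to\infty$, uniformly in $K$.
The parts inside are Hilbert--Schmidt and depend continuously on $K$. Thus the
three operators are compact and are norm continuous functions of $K\in\cQ$. Now
\[
I-F'_KF_K=K(1-|z|^2)K+Ku^*[u,K]K,
\]
and there is a similar formula for $I-F_KF'_K$. Hence both defects are compact and
norm continuous in $K$. Define $\iota(K)=\ind F_K$. Clearly $\iota(0)=0$.

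\emph{Step 2: continuity.} Let $K_i\to K$, and write $F_i,F_i',F$ for the
corresponding operators. After forming direct sums with one fixed Fredholm
operator and its parametrix, we may assume $\ind F=0$. Choose a finite rank
operator $V$ such that $F+V$ is invertible. Suppose that $(F_i+V)v_i\to0$ along a
subsequence, for unit vectors $v_i$. The identity
\[
v_i=(I-F_i'F_i)v_i-F_i'Vv_i+F_i'(F_i+V)v_i
\]
shows that $(v_i)$ has a norm convergent subsequence. Its limit is a unit vector in
the kernel of $F+V$, which is impossible. The same argument applies to the
adjoints. So $F_i+V$ is invertible for large $i$, and $\ind F_i=0$.

It follows that $g\mapsto\iota(K^g)$ is continuous on the connected group $G$, and
hence constant.

\emph{Step 3: the value at $\Pi$.} The range of $\Pi$ is the sum of a weighted
Bergman space $\mathcal A$ and its complex conjugate. Let $M_1,M_2$ be
multiplication by the coordinates on $\mathcal A$. On $\mathcal A\otimes\C^2$ the
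operator $F_\Pi$ is
\[
(f,g)\longmapsto(M_1f,M_2f)+(-M_2^*g,M_1^*g).
\]
The two summands are orthogonal because $M_1$ and $M_2$ commute. So the kernel
consists of the pairs $(0,g)$ with $g$ constant.

Let $(h_1,h_2)$ be orthogonal to the range. Orthogonality to the second summands
gives $z_1h_2=z_2h_1$, so $h_l=z_l\phi$ with $\phi$ holomorphic. Orthogonality to
the first summand, with $f$ a homogeneous part of $\phi$, shows that this part
vanishes. So the cokernel is zero, and the index on $\mathcal A\otimes\C^2$ is $1$.

Complex conjugation identifies the operator on the conjugate space with the
operator on $\mathcal A\otimes\C^2$ whose symbol is $\bar u$. Since $\bar u$ is
conjugate to $u$ by the constant matrix
$\bigl(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\bigr)$, this index is also $1$.
Therefore $\iota(\Pi)=2$.
\end{proof}

\section{Approximate Idempotents on the Quotients}

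Fix $r$, $p$ and $C\ge1$. For each $\nu$ choose a manifold $\Sigma_\nu$ from
Theorem \ref{th:gap}, of injectivity radius at least $\nu$ and so large that
Theorem \ref{th:local} applies. Let $Y_\nu$ be the resulting normed space. We
usually omit the index $\nu$ from $\Sigma$, $S$ and $n$. A \emph{proportion} means
a measure divided by $\mu(\Sigma)$.

For $a\in\Sigma$ choose $g_a\in G$ such that $g_a0$ lies over $a$, and write
$T^a=T^{g_a}$. The distance from $T^a$ to a $G$-invariant set of kernels does not
depend on the choice of $g_a$, and it is a continuous function of $a$. The same is
true of $\varrho(T_1^a,T_2^a)$.

Call an operator $Q$ on $Y_\nu$ \emph{admissible} if $\|Q\|\le C$ and
$\gamma_2(Q-Q^2)\le C$. We take $\cQ=\cQ(b)$, where $b$ is a sufficiently large
multiple of $C$, the multiple depending only on $m$.

\begin{lemma}\label{le:near}
Let $\eta>0$. As $\nu\to\infty$, the proportion of points $a\in\Sigma$ for which
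\begin{enumerate}
\item[(i)] $\varrho(T^a,0)\ge\eta$ tends to zero, uniformly over $T$ with
$\gamma_2(T)\le C$;
\item[(ii)] $\varrho(Q^a,\cQ)\ge\eta$ tends to zero, uniformly over admissible $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix $R$ and $\theta>0$. Consider the points $a$ such that $|T(z,w)|>\theta$
for some $z\in D(a,R)$ and some $w$. By Lemma \ref{le:op}(iii) and
\eqref{eq:growth}, their proportion is
\begin{equation}\label{eq:cheb}
\lesssim e^{4R}\theta^{-2}C^2n^{2/p'-1}.
\end{equation}
This tends to zero because $p'>2$, and (i) follows.

(ii) Suppose the assertion fails. Then along a subsequence there are admissible
operators $Q=Q_\nu$ for which the set in question has proportion at least $c>0$.
Write $t=t_Q$. We claim that a point $a=a_\nu$ can be chosen in this set so that
the following hold, with $R_\nu\to\infty$, $\theta_\nu\to0$, and constants $M_R$
independent of $\nu$.
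\begin{enumerate}
\item[(a)] No pair $(x,y)\in W_Q$ has $y\in D(a,R_\nu)$.
\item[(b)] $|(Q-Q^2)(z,w)|\le\theta_\nu$ for all $z\in D(a,R_\nu)$ and all $w$.
\item[(c)] $\sum_{x\in S\cap D(a,R+1)}\sum_yt(x,y)^2\le M_R$ for every positive
integer $R$.
\end{enumerate}
Condition (a) excludes a proportion $\lesssim e^{4R_\nu}/\nu$, and (b) excludes the
proportion given by \eqref{eq:cheb}. Both tend to zero if $R_\nu$ and $\theta_\nu$
vary slowly enough. By Lemma \ref{le:op}(i) we have $\sum_{x,y}t(x,y)^2\lesssim C^2n$.
So the mean over $a$ of the left side of (c) is $\lesssim C^2e^{4R}$. By Markov's
inequality we can choose $M_R$ so that (c) excludes a proportion at most
$2^{-R-1}c$ for each $R$. This proves the claim.

The kernels $Q^{a}$ are uniformly bounded, so along a further subsequence they
converge to some $K\in\cK$. Since the injectivity radii tend to infinity, (a) and
Theorem \ref{th:local} give $|K(z,w)|\le be^{-6d(z,w)}$.

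It remains to show that $K$ is idempotent. Fix $z,w\in D(0,R)$ and $R'>R+2$. Let
$V_x$ and $V_y$ be the cells containing the images of $g_az$ and $g_aw$. For large
$\nu$ the ball $D(0,R')$ embeds in $\Sigma$. By the Cauchy--Schwarz inequality,
\begin{multline*}
\Bigl|(Q^2)^a(z,w)-\int_{D(0,R')}Q^a(z,v)Q^a(v,w)\,d\mu(v)\Bigr|\\
\lesssim\Bigl(\sum_{s\in S}t(x,s)^2\Bigr)^{1/2}
\Bigl(\sum_{s\in S,\ d(s,a)>R'-1}t(s,y)^2\Bigr)^{1/2}.
\end{multline*}
The first factor is at most $M_R^{1/2}$ by (c). In the second factor, (a) gives
$t(s,y)\lesssim Ce^{-6(R'-R)}$ for large $\nu$. Also $\sum_st(s,y)^p\lesssim C^p$
by Lemma \ref{le:op}(i). So the second factor is $\lesssim Ce^{-3(2-p)(R'-R)}$.
By (b), $(Q^2)^a(z,w)\to K(z,w)$. Letting first $\nu\to\infty$ and then
$R'\to\infty$, we obtain
\[
K(z,w)=\int_\B K(z,v)K(v,w)\,d\mu(v).
\]
Thus $K\in\cQ$, which contradicts $\varrho(Q^a,\cQ)\ge\eta$.
\end{proof}

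\section{Nonexistence of Chains}

\begin{theorem}\label{th:chain}
For every $\frac32\le r<p<2$ and $C\ge1$, the space $Y_\nu$ has no $C$-chain when
$\nu$ is large.
\end{theorem}
\begin{proof}
By Proposition \ref{pr:index}, the sets $\cQ_l=\iota^{-1}(l)$ are compact and
$G$-invariant, and only finitely many of them are nonempty. Choose $\eta>0$ so
that their mutual distances are at least $3\eta$. For an admissible $Q$ put
\[
\Omega_l(Q)=\{a\in\Sigma:\varrho(Q^a,\cQ_l)<\eta\},\qquad
\Omega_*(Q)=\bigcup_{l\ne0}\Omega_l(Q).
\]
Suppose that $a\in\Omega_l(Q)$ and $d(a,a')\le1$. We may choose $g_{a'}=g_ah$ with
$d(h0,0)\le1$. By \eqref{eq:shift}, $Q^{a'}$ is within $2\eta$ of $\cQ_l$. So $a'$
lies in no $\Omega_{l'}(Q)$ with $l'\ne l$. In particular $\Omega_0(Q)$ and
$\Omega_*(Q)$ are at distance at least $1$.

By Lemma \ref{le:near}(ii), the complement of their union has proportion tending to
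zero, uniformly in $Q$. Lemma \ref{le:gap} now shows that, for large $\nu$ and every
admissible $Q$, exactly one of $\Omega_0(Q)$ and $\Omega_*(Q)$ has proportion at
least $\frac9{10}$. Say that $Q$ is \emph{trivial} if this set is $\Omega_0(Q)$.

The zero operator is trivial. For large $\nu$ the identity is not, since
\eqref{eq:PPi} gives $\Omega_2(I)=\Sigma$. So a $C$-chain would contain a trivial
operator $Q_i$ followed by a nontrivial operator $Q_{i+1}$. The set
$\Omega_0(Q_i)\cap\Omega_*(Q_{i+1})$ then has proportion at least $\frac45$. Apply
Lemma \ref{le:near}(i) to $Q_{i+1}-Q_i$. For large $\nu$, this set contains a point
$a$ with $\varrho(Q_i^a,Q_{i+1}^a)<\eta$. Then $\cQ_0$ is at distance less than
$3\eta$ from some $\cQ_l$ with $l\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
Choose $m$ with $b_m<\varepsilon/4$. Then choose $r$ so close to $2$ that
$a_m^{2/r-1}<1+\varepsilon/4$, and take any $p\in(r,2)$. Apply Theorem
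\ref{th:chain} and Proposition \ref{pr:dil}, with $\theta$ small.
\end{proof}

\chapter{The Example}

We first record a consequence of compactness.

\begin{lemma}\label{le:hilb}
For each integer $N\ge0$ there is $r_0<2$ with the following property. If
$r_0\le r<2$, then every space of dimension at most $N$ which satisfies the
inequality of Proposition \ref{pr:dil}(ii) is $2$-isomorphic to a Hilbert space.
\end{lemma}
\begin{proof}
Otherwise take counterexamples of a fixed dimension with $r\to2$, and pass to a
limit in the Banach--Mazur compactum. The limit satisfies
$\|f+g\|^2+\|f-g\|^2\le2(\|f\|^2+\|g\|^2)$. Applying this to $f+g$ and $f-g$ gives
equality. So the limit is a Hilbert space, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Fix $m$ with $b_m<\varepsilon/4$. We construct spaces $Y_1,Y_2,\dots$ inductively;
from here on the subscript denotes the step of this induction. Put
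$N_j=\sum_{i<j}\dim Y_i$. Choose $r_j\in[\frac32,2)$ so that
$a_m^{2/r_j-1}<1+\varepsilon/4$ and so that Lemma \ref{le:hilb} applies with
$N=N_j$. Choose $p_j\in(r_j,2)$. By Theorem \ref{th:chain} there is a space $Y_j$,
built with these exponents, which has no $C_j$-chain, where
\[
C_j=j^2(2+N_j).
\]
Proposition \ref{pr:dil} provides $Z_j$, $J_j$, $R_j$ with $R_jJ_j=I$, with
$\|J_j\|$ and $\|R_j\|$ bounded uniformly in $j$, and with
$\|J_j\|\|R_j\|\le1+\varepsilon$. Set
\[
X=\Bigl(\bigoplus_jY_j\Bigr)_{\ell_2},\qquad Z=\Bigl(\bigoplus_jZ_j\Bigr)_{\ell_2}.
\]
The space $Z$ has a $1$-unconditional basis. It is a subspace of an $\ell_2$-sum of
spaces $\ell_{p_j}(L_{r_j}(\C^2))$ with all exponents in $[\frac32,2]$, so it is
uniformly convex. The operator $\bigoplus_jJ_jR_j$ is a projection on $Z$ of norm
at most $1+\varepsilon$, and its range is isomorphic to $X$.

Suppose that $X$ has a Schauder basis. Let $S_0=0,S_1,S_2,\dots$ be its partial sum
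projections, with $\|S_k\|\le K$. Fix $j\ge K$. Let $\pi_i$ be the coordinate
projection of $X$ onto $Y_i$, and put $Q_k=\pi_jS_k|_{Y_j}$. Then $\|Q_k\|\le K$.
The difference $Q_{k+1}-Q_k$ has rank at most one, so
$\gamma_2(Q_{k+1}-Q_k)\le2K\le C_j$. Since $S_k^2=S_k$,
\[
Q_k-Q_k^2=\pi_jS_k(I-\pi_j)S_k|_{Y_j}.
\]
This operator factors through the $\ell_2$-sum of the spaces $\pi_iS_kY_j$,
$i\ne j$. For $i<j$ such a space has dimension at most $N_j$. For $i>j$ it is a
subspace of $Y_i$ of dimension at most $\dim Y_j\le N_i$, so it is $2$-isomorphic
to a Hilbert space. The sum is therefore $(2+N_j)$-isomorphic to a Hilbert space,
and
\[
\gamma_2(Q_k-Q_k^2)\le K^2(2+N_j)\le C_j .
\]
Finally, $Q_k\to I$ on the finite-dimensional space $Y_j$, so
$\gamma_2(I-Q_k)\le1$ for some $k$. Then $Q_0,\dots,Q_k,I$ is a $C_j$-chain on
$Y_j$. This contradiction proves the complex case.

For the real case consider the map $\kappa(f_1,f_2)=(\bar f_2,\bar f_1)$. It is a
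conjugate-linear isometric involution of each $Y_j$ and $Z_j$, and it commutes with
$P$, $J_j$ and $R_j$. Let $X_{\mathbb R}$ and $Z_{\mathbb R}$ be its fixed spaces in
$X$ and $Z$. The real space $Z_{\mathbb R}$ is uniformly convex. The step functions
$(1,1)1_{\Omega}$ and $(i,-i)1_{\Omega}$, with $\Omega$ running through the
partitions used in Proposition \ref{pr:dil}(iii), form a $1$-unconditional basis of
it. Our projection restricts to a projection on $Z_{\mathbb R}$ whose range is
isomorphic to $X_{\mathbb R}$. Since $X=X_{\mathbb R}\oplus iX_{\mathbb R}$, a real
Schauder basis of $X_{\mathbb R}$ would be a complex Schauder basis of $X$. Hence
$X_{\mathbb R}$ has none.
\end{proof}

\begin{remark}
The same proof shows that $X\oplus\ell_2$ has no basis. Since $X$ is reflexive,
$X^*$ has no basis either. On the other hand, $X$ has a $1$-unconditional
finite-dimensional decomposition, so the bound on the dimensions in the theorem of
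\cite{CK} cannot be removed.
\end{remark}

The last observation leaves a natural question, which we cannot answer.

\bigskip
\noindent{\bf Problem A.} Does every Banach space with a framing have a
finite-dimensional decomposition?

\backmatter

\begin{thebibliography}{BPCMM}

\bibitem[ASS]{ASS} J. Avron, R. Seiler and B. Simon, \emph{The index of a pair of
projections}, J. Funct. Anal. \textbf{120} (1994), 220--237.

\bibitem[BPCMM]{BPCMM} C. Brouder, G. Panati, M. Calandra, C. Mourougane and
N. Marzari, \emph{Exponential localization of Wannier functions in insulators},
Phys. Rev. Lett. \textbf{98} (2007), 046402.

\bibitem[CHL]{CHL} P. G. Casazza, D. Han and D. R. Larson, \emph{Frames for Banach
spaces}, Contemp. Math. \textbf{247} (1999), 149--182.

\bibitem[CK]{CK} P. G. Casazza and N. J. Kalton, \emph{Unconditional bases and
unconditional finite-dimensional decompositions in Banach spaces}, Israel J. Math.
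\textbf{95} (1996), 349--373.

\bibitem[Cl]{Cl} L. Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent.
Math. \textbf{151} (2003), 297--328.

\bibitem[Gl]{Gl} E. D. Gluskin, \emph{The diameter of the Minkowski compactum is
roughly equal to $n$}, Funct. Anal. Appl. \textbf{15} (1981), 57--58.

\bibitem[GM]{GM} W. T. Gowers and B. Maurey, \emph{Banach spaces with small spaces
of operators}, Math. Ann. \textbf{307} (1997), 543--568.

\bibitem[HLLL]{HLLL} D. Han, D. R. Larson, B. Liu and R. Liu, \emph{Operator-valued
measures, dilations, and the theory of frames}, Mem. Amer. Math. Soc. \textbf{229}
(2014), no. 1075.

\bibitem[JRZ]{JRZ} W. B. Johnson, H. P. Rosenthal and M. Zippin, \emph{On bases,
finite dimensional decompositions and weaker structures in Banach spaces}, Israel
J. Math. \textbf{9} (1971), 488--506.

\bibitem[KW]{KW} N. J. Kalton and G. V. Wood, \emph{Orthonormal systems in Banach
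spaces and their applications}, Math. Proc. Cambridge Philos. Soc. \textbf{79}
(1976), 493--510.

\bibitem[Ki]{Ki} A. Kitaev, \emph{Anyons in an exactly solved model and beyond},
Ann. Physics \textbf{321} (2006), 2--111.

\bibitem[LT]{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces I},
Springer, 1977.

\bibitem[LuT]{LuT} M. Ludewig and G. C. Thiang, \emph{Large-scale geometry
obstructs localization}, J. Math. Phys. \textbf{63} (2022), 091902.

\bibitem[Pe]{Pe} A. Pe{\l}czy\'nski, \emph{Any separable Banach space with the
bounded approximation property is a complemented subspace of a Banach space with a
basis}, Studia Math. \textbf{40} (1971), 239--243.

\bibitem[Ru]{Ru} W. Rudin, \emph{Function Theory in the Unit Ball of $\C^n$},
Springer, 1980.

\bibitem[Sz]{Sz} S. J. Szarek, \emph{A Banach space without a basis which has the
bounded approximation property}, Acta Math. \textbf{159} (1987), 81--98.

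\bibitem[Th]{Th} D. J. Thouless, \emph{Wannier functions for magnetic sub-bands},
J. Phys. C \textbf{17} (1984), L325--L327.

\bibitem[Ve]{Ve} U. Venugopalkrishna, \emph{Fredholm operators associated with
strongly pseudoconvex domains in $\C^n$}, J. Funct. Anal. \textbf{9} (1972),
349--373.

\end{thebibliography}

\end{document}
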